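\documentclass[11pt]{amsart}

\usepackage{amsthm,amsmath,amssymb,mathtools}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\sm}{\setminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}

\title[Minimum $\ell$-degrees and multipartite matchings]{Minimum $\ell$-degree conditions for matchings in multipartite hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bowtell and Mycroft proved that a large $k$-partite $k$-uniform hypergraph with vertex classes of size~$n$ and minimum codegrees $a_1,\dots,a_k$ has a matching of size $\min\{n-1,\sum a_i\}$, and asked what happens for $\ell$-degrees with $\ell<k-1$. We extend their theorem to every~$\ell$: the same conclusion holds if, for each set~$I$ of~$\ell$ classes, every $\ell$-tuple from these classes has degree at least $n^{k-\ell}-\prod_{j\notin I}(n-a_j)$. This is best possible. We also determine the minimum $\ell$-degree threshold for a perfect matching asymptotically for all~$k$ and~$\ell$, and exactly whenever $\ell\le k-2$ and $(1-1/k)^{k-\ell}>1/2$. The main tool is an inequality of Samuels type which controls several partial sums of independent random variables at once.
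\end{abstract}

\maketitle

\section{Introduction}

Let~$H$ be a \emph{$k$-partite $k$-graph} with vertex classes $V_1,\dots,V_k$, so that each edge consists of one vertex from each class. A \emph{matching} is a set of disjoint edges, and is \emph{perfect} if it covers all vertices; the greatest size of a matching in~$H$ is denoted by~$\nu(H)$. For $I\subseteq[k]$, an \emph{$I$-tuple} is a set formed by one vertex from~$V_i$ for each $i\in I$, and its \emph{degree} is the number of edges containing it. We write~$\delta_I(H)$ for the least degree of an $I$-tuple, and $\delta^*_\ell(H):=\min_{|I|=\ell}\delta_I(H)$. Completing work of Han, Zang and Zhao~\cite{HZZ}, Bowtell and Mycroft found how large a matching is forced by the degrees with $|I|=k-1$, which are known as codegrees.

\begin{theorem}[\cite{BM}]\label{thm_BM}
Let $k\ge3$, let~$n$ be sufficiently large, and let~$H$ be a $k$-partite $k$-graph with vertex classes of size~$n$. If $\delta_{[k]\sm\{i\}}(H)\ge a_i$ for all $i\in[k]$, then $\nu(H)\ge\min\{n-1,\sum_{i}a_i\}$.
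\end{theorem}

They closed their paper by asking for bounds on~$\nu(H)$ under the analogous conditions on $\ell$-tuples with $\ell<k-1$. Our main result gives such a bound for every~$\ell$, with no error term and no restriction on the relative sizes of the~$a_i$. Theorem~\ref{thm_BM} is the case $\ell=k-1$.

\begin{theorem}\label{thm_main}
For every $k\ge3$ there is~$n_0$ with the following property. Let $1\le\ell\le k-1$, let~$H$ be a $k$-partite $k$-graph with vertex classes of size $n\ge n_0$, and let $a_1,\dots,a_k$ be real numbers between~$0$ and~$n$. If
\begin{equation}\label{eq_deg}
\delta_I(H)\ge n^{k-\ell}-\prod_{j\notin I}(n-a_j)\qquad\text{for all $I\subseteq[k]$ with $|I|=\ell$,}
\end{equation}
then
$$\nu(H)\ge\min\Big\{n-1,\sum_{i=1}^k a_i\Big\}.$$
\end{theorem}

Two standard constructions show that neither term of the minimum can be increased in general.

\begin{example}[Space barrier]\label{ex_space}
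Given integers~$a_i$, choose $A_i\subseteq V_i$ of size~$a_i$, and take as edges all $[k]$-tuples meeting $A:=\bigcup_iA_i$. Then~\eqref{eq_deg} holds for every~$\ell$, and $\nu(H)\le|A|=\sum_ia_i$.
\end{example}

\begin{example}[Divisibility barrier]\label{ex_div}
Choose $A_i\subseteq V_i$ of size $\lfloor n/2\rfloor$, and if necessary add a vertex to~$A_k$ so that $A:=\bigcup_iA_i$ has odd size. Take as edges all $[k]$-tuples with an even number of vertices in~$A$. There is no perfect matching. The degree of an $I$-tuple with $|I|=\ell$ is $\frac12\big(n^{k-\ell}\pm\prod_{j\notin I}(n-2|A_j|)\big)$, which is at least $\lfloor n^{k-\ell}/2\rfloor$ when $\ell\le k-2$.
\end{example}

Our second theorem says that the last edge can be found as soon as the vertex degrees exceed those of Example~\ref{ex_div}.

\begin{theorem}\label{thm_perfect}
In the setting of Theorem~\ref{thm_main}, suppose that~\eqref{eq_deg} holds with $\ell\le k-2$ and $\sum_ia_i>n-1$. If also $\delta_1^*(H)>n^{k-1}/2$, then~$H$ has a perfect matching.
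\end{theorem}

Taking all the~$a_i$ equal, and slightly larger than~$s/k$ or $(n-1)/k$, we obtain the following Dirac-type statement.

\begin{corollary}\label{cor_dirac}
Let $1\le\ell\le k-2$, let~$n$ be sufficiently large, and let~$H$ be a $k$-partite $k$-graph with vertex classes of size~$n$.
\begin{enumerate}[(i)]
\item If $0\le s\le n-2$ and $\delta^*_\ell(H)>n^{k-\ell}-(n-\frac sk)^{k-\ell}$, then $\nu(H)>s$.
\item If $\delta^*_\ell(H)>\max\big\{\frac12n^{k-\ell},\,n^{k-\ell}-(n-\frac{n-1}k)^{k-\ell}\big\}$, then~$H$ has a perfect matching.
\end{enumerate}
\end{corollary}

Part~(i) is exactly best possible when~$k$ divides~$s$. Writing $m'_\ell(k,n)$ for the least value of~$\delta^*_\ell(H)$ which forces a perfect matching, part~(ii) and the two examples give
$$m'_\ell(k,n)=\max\Big\{\frac12,\,1-\Big(1-\frac1k\Big)^{k-\ell}\Big\}\,n^{k-\ell}+O(n^{k-\ell-1}).$$
When the maximum is~$1/2$ they give the exact value $m'_\ell(k,n)=\lfloor n^{k-\ell}/2\rfloor+1$ for $\ell\le k-2$ and all large~$n$. Otherwise they give the exact value for large $n\equiv1\pmod k$.

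\subsection{Wider context}

The codegree threshold $m'_{k-1}(k,n)$ was found asymptotically by K\"uhn and Osthus~\cite{KO}. Aharoni, Georgakopoulos and Spr\"ussel~\cite{AGS} showed that codegrees above~$n/2$ suffice, and Lu, Wang and Yu~\cite{LWYu2} obtained the exact value. That codegree~$n/k$ forces a matching of size~$n-1$ was proved in~\cite{HZZ} and~\cite{LWYu1}. Pikhurko~\cite{P} showed that $m'_\ell(k,n)\sim n^{k-\ell}/2$ for $\ell\ge k/2$. At the other end of the range, $m'_1(k,n)$ was determined for all large~$n$ by Lo and Markstr\"om~\cite{LM} for $k=3$, by Lu, Wang and Yuan~\cite{LWYuan} for $k=4$, and recently by Han, Lu, Wang and Yuan~\cite{HLWY} for $k\ge5$. To our knowledge, $m'_\ell(k,n)$ had not been determined in general even asymptotically for $2\le\ell<k/2$, nor exactly for $2\le\ell\le k-2$, and a sharp result for arbitrary $a_1,\dots,a_k$ was available only for codegrees.

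Alon, Frankl, Huang, R\"odl, Ruci\'nski and Sudakov~\cite{AFHRRS} connected problems of this kind to tail bounds for sums of independent non-negative random variables. The two main conjectures about such sums were settled in 2026: Feige's by Fu, Han, Wang, Yan, Zhang and Zhou~\cite{Fu} and by Nie and Wei~\cite{NW}, and Samuels' by Ling~\cite{Ling}. Han and Nie~\cite{HN} refined Ling's theorem. The note of Milojevi\'c and Sudakov~\cite{MS} gives an account of these results and their consequences for non-partite hypergraphs.

\subsection{Main ideas}

As in~\cite{AFHRRS}, linear programming duality turns the absence of a large matching into a vertex weighting of small total weight. The weights of random vertices of $V_1,\dots,V_k$ are independent random variables $X_1,\dots,X_k$, and with $p_j=a_j/n$ the degree condition becomes $\PP(\sum_{j\in J}X_j<1)\le\prod_{j\in J}(1-p_j)$ for all sets~$J$ of size $k-\ell$.

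\medskip\noindent{\bf A simultaneous tail inequality.}
Theorem~\ref{thm_prob} states that if these inequalities hold and $\sum\EE X_j\le\sum p_j\le1$, then the~$X_j$ are the Bernoulli variables arising from Example~\ref{ex_space}. When the~$p_j$ are equal one can discard the variable of largest mean and apply an inequality of Cao, Liu and Zhang~\cite{CLZ} to a single sum, as is done in~\cite{HLWY}. In general no bound on a single sum in terms of the means can suffice. For instance, take $\ell=1$, $(p_1,p_2,p_3)=(0.8,0.1,0.1)$ and means $(0.78,0.11,0.11)$. Bernoulli variables satisfy the inequality for $J=\{2,3\}$, and the choice $X_2=X_3=0.11$, $X_1\in\{0,0.89\}$ satisfies the other two. We must show that the three inequalities cannot hold together.

The quantity $\EE(1-S\mid S<1)$, which plays a central role in~\cite{HN}, measures the scale on which a sum~$S$ fluctuates below~$1$. Our key step, Lemma~\ref{lem_key}, shows that the scale of one sum still gives a sharp bound after a variable is removed and another is added. This lets us bound all the sums which omit one variable in terms of a common scale.

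\medskip\noindent{\bf Outline proof of Theorems~\ref{thm_main} and~\ref{thm_perfect}.}
We use the stability method. In Section~\ref{sec_ext} we find the matching when~$H$ resembles Example~\ref{ex_space}. The argument is carried out at the scale $n-\max_ia_i$, so it also covers the case in which one~$a_i$ is very close to~$n$. In all other cases Theorem~\ref{thm_prob} gives either the required matching or an almost perfect one. We complete the latter by lattice-based absorption, following Han~\cite{Han} (see also~\cite{KM,RRS}). This labels the vertices by elements of an abelian group so that small sets with sum zero can be absorbed. We show in Section~\ref{sec_abs} that the sums of $[k]$-tuples form a subgroup, so a single uncovered $[k]$-tuple corrects any divisibility problem.

\subsection{Notation}

We write $[k]:=\{1,\dots,k\}$ and $x_+:=\max\{x,0\}$. A \emph{non-edge} is a $[k]$-tuple which is not an edge. For $B\subseteq V(H)$ we write $B_j:=B\cap V_j$, call~$B$ \emph{balanced} if the sets~$B_j$ have equal size, and let~$e(B)$ be the number of edges inside~$B$. For random variables~$X_j$ we put $X_J:=\sum_{j\in J}X_j$. Whenever numbers $p_1,\dots,p_k$ are given, $q(J):=\prod_{j\in J}(1-p_j)$.

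\section{Simultaneous bounds for sums of independent variables}\label{sec_prob}

For $U>0$, say that a non-negative random variable~$S$ is \emph{$(U,T)$-wide} if there is some $t\le T$ with
$$\EE(t-S)_+\ge U\,\PP(S<t)>0.$$
Allowing $t<T$ makes this property hereditary.

\begin{fact}\label{fact_wide}
If~$S$ and~$X$ are independent and non-negative, and $S+X$ is $(U,T)$-wide, then so is~$S$.
\end{fact}

\begin{proof}
Let~$t$ be as in the definition for $S+X$, and put $g(x):=\EE(t-x-S)_+-U\,\PP(S<t-x)$. Then $\EE g(X)\ge0$. The function~$g$ vanishes outside the set $\{x:\PP(S<t-x)>0\}$, and~$X$ lies in this set with positive probability. So $g(x)\ge0$ for some $x\ge0$ in this set.
\end{proof}

In the next lemma nothing is assumed about~$X_h$ except its mean. If $\EE X_K<T$ and $U=\EE(T-X_K\mid X_K<T)$, then the hypothesis holds by Fact~\ref{fact_wide}, and one recovers the inequality of Han and Nie~\cite{HN}.

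\begin{lemma}\label{lem_key}
Let $(X_j)_{j\in K}$ be finitely many independent non-negative random variables with means~$\mu_j$, and suppose that $z:=T-\sum_{j\in K}\mu_j\ge0$. If $X_{K\sm\{h\}}$ is $(U,T)$-wide for some $h\in K$, then there are numbers $0\le d_j\le\mu_j$ with $\sum_{j\in K}d_j\le(U-z)_+$ such that
$$\EE(T-X_K)_+\ge U\prod_{j\in K}\Big(1-\frac{d_j}U\Big).$$
\end{lemma}

\begin{proof}
We use induction on~$|K|$. If $z+\mu_h\ge U$, take $d_h:=(U-z)_+$ and all other~$d_j$ zero. The right hand side is then $\min\{U,z\}$, and the left hand side is at least~$z$. This covers the case $K=\{h\}$, since the zero variable is $(U,T)$-wide only if $T\ge U$.

So suppose that $z+\mu_h<U$. Let $S:=X_{K\sm\{h\}}$, let $t\le T$ witness that~$S$ is $(U,T)$-wide, and put
$$T':=\max\{T-\mu_h,t\},\qquad d_h:=T'-(T-\mu_h).$$
Then $0\le d_h\le\mu_h$, and either $d_h=0$ or $T'=t$. Applying Jensen's inequality to~$X_h$ we get
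\begin{align*}
\EE(T-X_K)_+\ge\EE(T'-d_h-S)_+&\ge\EE(T'-S)_+-d_h\PP(S<T')\\
&\ge\Big(1-\frac{d_h}U\Big)\EE(T'-S)_+.
\end{align*}
Now~$S$ is $(U,T')$-wide, and remains so when a summand is removed. Since $T'-\EE S=z+d_h$ lies between~$0$ and~$U$, the induction hypothesis for $K\sm\{h\}$ and~$T'$ provides the remaining~$d_j$, with sum at most $U-z-d_h$.
\end{proof}

We also need to compare two space barriers with each other.

\begin{proposition}\label{prop_compare}
Let $1\le m\le k-1$, and let $0<b_j\le n$ and $0\le x_j\le n$ for $j\in[k]$. Suppose that $\sum_jb_j\ge(k-1)n$ and $t:=\sum_j(x_j-b_j)\ge0$. Then some $m$-set $J\subseteq[k]$ satisfies $\prod_{j\in J}x_j\ge e^{t/(kn)}\prod_{j\in J}b_j$, with strict inequality unless $x_j=b_j$ for all $j\in[k]$.
\end{proposition}

\begin{proof}
Let $N:=\sum_jx_j$. The numbers $mx_j/N$ lie between~$0$ and~$1$ and sum to~$m$, so there is a random $m$-set~$J$ with $\PP(j\in J)=mx_j/N$ for all~$j$. Since $x\log(x/b)\ge x-b$, with equality only for $x=b$, we have
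\[\EE\sum_{j\in J}\log\frac{x_j}{b_j}=\frac mN\sum_{j=1}^kx_j\log\frac{x_j}{b_j}\ge\frac{mt}N\ge\frac t{kn}.\qedhere\]
\end{proof}

We can now prove the main result of this section.

\begin{theorem}\label{thm_prob}
Let $1\le m\le k-1$, and let $0\le p_1,\dots,p_k<1$ satisfy $\sum_jp_j\le1$. Let $X_1,\dots,X_k$ be independent non-negative random variables with $\sum_j\EE X_j\le\sum_jp_j$. If $\PP(X_J<1)\le q(J)$ for every $m$-set $J\subseteq[k]$, then $\PP(X_j=1)=p_j$ and $\PP(X_j=0)=1-p_j$ for every~$j$.
\end{theorem}

\begin{proof}
We may assume that $\sum_jp_j>0$. For $j\in J$, the event $X_J<1$ is contained in the event $X_{J\sm\{j\}}<1$, which does not depend on~$X_j$. So the Loomis--Whitney inequality for product measures (see~\cite{Finner}) gives
$$\PP(X_J<1)^{|J|-1}\le\prod_{j\in J}\PP(X_{J\sm\{j\}}<1).$$
Hence the hypothesis for~$m$ implies that for~$m+1$, and we may take $m=k-1$.

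Write $\mu_j:=\EE X_j$, $s:=\sum_j\mu_j$, $S_i:=X_{[k]\sm\{i\}}$, $f_i:=\PP(S_i<1)$ and $g_i:=\EE(1-S_i)_+$. We have $1-s+\mu_i\le g_i\le f_i$, so some~$g_i$ is positive. Let~$U$ be the largest of the ratios $g_i/f_i$ with $f_i>0$, attained at $i=h$. Then $0<U\le1$, the sum~$S_h$ is $(U,1)$-wide, and
$$1-s+\mu_i\le g_i\le Uf_i\le U\qquad\text{for all }i.$$
In particular $\mu_i<U$: otherwise $s=1$ and $f_i=1$, whereas $f_i=1$ forces $p_j=0$ for all $j\ne i$ and so $s\le p_i<1$. Also $r:=1-(1-s)/U$ satisfies $0\le r\le s$.

Choose $\alpha_1,\dots,\alpha_k$ to minimise $\prod_j(1-\alpha_j)$ subject to $0\le\alpha_j\le\mu_j/U$ and $\sum_j\alpha_j\le r$. Fix $i\in[k]$. By removing one summand from~$S_i$ we can obtain a subsum of~$S_h$, which is $(U,1)$-wide by Fact~\ref{fact_wide}. So Lemma~\ref{lem_key} applies to~$S_i$ with $T=1$, and gives numbers $(d_j)_{j\ne i}$ with sum at most $Ur-\mu_i$. Setting $d_i:=\mu_i$, the numbers~$d_j/U$ satisfy the constraints on the~$\alpha_j$. Therefore
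\begin{equation}\label{eq_chain}
\prod_{j\ne i}(1-p_j)\ge f_i\ge\frac{g_i}U\ge\frac{1-\alpha_i}{1-\mu_i/U}\prod_{j\ne i}(1-\alpha_j)\ge\prod_{j\ne i}(1-\alpha_j).
\end{equation}
This holds for every~$i$, and $\sum_j\alpha_j\le s\le\sum_jp_j$. So Proposition~\ref{prop_compare}, with $n=1$, $b_j=1-p_j$ and $x_j=1-\alpha_j$, shows that $\alpha_j=p_j$ for all~$j$. Thus equality holds throughout~\eqref{eq_chain}, and in particular $\mu_i=Up_i$. Now $\sum_jp_j\le s=U\sum_jp_j$, so $U=1$.

It follows that $g_i=f_i$, that is, $\PP(0<S_i<1)=0$. Hence $\prod_{j\ne i}\PP(X_j=0)=\prod_{j\ne i}(1-p_j)>0$, and $\PP(0<X_j<1)=0$ for $j\ne i$. Markov's inequality gives $\PP(X_j=0)\ge1-p_j$, so equality holds for every~$j$, and then $\PP(X_j=1)=p_j$.
\end{proof}

\section{The extremal case}\label{sec_ext}

In view of Theorem~\ref{thm_BM}, we fix from now on $k\ge3$ and $1\le\ell\le k-2$, and put $m:=k-\ell\ge2$. The letter~$J$ denotes an $m$-subset of~$[k]$ and~$I$ denotes its complement.

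It is convenient to work with a sequence of $k$-partite $k$-graphs~$H$ whose class size~$n$ tends to infinity, each equipped with real numbers $a_1\ge\dots\ge a_k\ge0$. We call the sequence \emph{admissible} if~\eqref{eq_deg} holds, $\sum_ja_j<n$, and each $a_j/n$ converges to a limit~$p_j$. Put $b_j:=n-a_j$ and $b:=b_1$. Then~\eqref{eq_deg} says that every $I$-tuple lies in at most $\prod_{j\in J}b_j$ non-edges. Note that $b_j\ge n/2$ for $j\ge2$, whereas~$b$ is positive but may be bounded. An admissible sequence is \emph{extremal} if there are sets $B\subseteq V(H)$ such that
\begin{enumerate}[(E1)]
\item $|B_j|=(1+o(1))b_j$ for all~$j$, and $|B|=\sum_jb_j+o(b)$;
\item $\prod_{j\in J}|B_j|\ge\prod_{j\in J}b_j-o(bn^{m-1})$ for all~$J$;
\item $e(B)=o(b^2n^{k-2})$.
\end{enumerate}
In this section the constants in $O(\cdot)$ depend only on~$k$. We use the following theorem of Daykin and H\"aggkvist.

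\begin{theorem}[\cite{DH}]\label{thm_DH}
A $k$-partite $k$-graph with vertex classes of size~$N$ in which each vertex lies in fewer than $N^{k-1}/k$ non-edges has a perfect matching.
\end{theorem}

\begin{lemma}\label{lem_ext}
In an extremal sequence, $\nu(H)\ge\sum_ja_j$ for all large~$n$.
\end{lemma}

\begin{proof}
Fix a constant $\theta>0$ which is small in terms of~$k$, and put $D:=bn^{k-2}$. We use repeatedly that, of the $[k]$-tuples containing a given vertex, only~$o(D)$ meet a given set of~$o(b)$ other vertices. Let~$d_B(v)$ be the number of edges containing~$v$ whose other vertices lie in~$B$. A \emph{$B$-gap} is a non-edge with exactly one or two vertices outside~$B$.

If an $I$-tuple $x\subseteq B$ lies in~$d$ edges inside~$B$, then it lies in $\prod_{j\in J}|B_j|-d$ non-edges inside~$B$, and so by~(E2) in at most $d+o(bn^{m-1})$ other non-edges. Since $\ell\le k-2$, every $B$-gap containing a vertex $v\in B$ contains such a tuple~$x$ with $v\in x$. Summing over the $O(n^{\ell-1})$ choices of~$x$, we find that
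\begin{equation}\label{eq_gaps}
\text{each $v\in B$ lies in at most $O(d_B(v))+o(D)$ $B$-gaps.}
\end{equation}
By~(E3), there are therefore $o(bn^{k-1})$ $B$-gaps, of which~$o(bD)$ meet~$B_1$. Call a vertex outside~$B$ \emph{good} if it lies in at most $\theta n^{k-1}$ $B$-gaps, of which at most~$\theta D$ meet~$B_1$. All but~$o(b)$ vertices outside~$B$ are good, and by~(E1) every good vertex~$v$ has $d_B(v)>\theta D$.

Let $C:=\{v\in V(H):d_B(v)\le\theta D\}$ and $A:=V(H)\sm C$. By the above and~(E3) we have $|B\triangle C|=o(b)$. So (E1), (E2) and hence~\eqref{eq_gaps} hold with~$C$ in place of~$B$, and we obtain the following properties.
\begin{enumerate}[(a)]
\item Each $v\in C$ has $d_C(v)\le2\theta D$ and lies in $O(\theta D)$ $C$-gaps.
\item Each $v\in A$ has $d_C(v)\ge\theta D/2$. The set~$A$ consists of the good vertices and~$o(b)$ others, which we call \emph{bad}.
\item Each good vertex lies in at most $2\theta n^{k-1}$ $C$-gaps, of which at most~$2\theta D$ meet~$C_1$.
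\end{enumerate}
We now build the matching in four steps.

\emph{Step 1.} Let $t:=\sum_ja_j-|A|=|C|-\sum_jb_j$, so $t=o(b)$. We choose $\lceil t_+\rceil$ disjoint edges inside~$C$. To see that this is possible when $t>0$, apply Proposition~\ref{prop_compare} with $x_j=|C_j|$. For the resulting~$J$, each $I$-tuple lies in at most $e^{-t/(kn)}\prod_{j\in J}|C_j|$ non-edges, so
$$e(C)\ge(1-e^{-t/(kn)})\prod_{j=1}^k|C_j|\ge\frac{tD}{2k3^k}.$$
By~(a), a maximal matching inside~$C$ has at least $e(C)/(2k\theta D)\ge t$ edges.

\emph{Step 2.} We greedily cover each bad vertex by an edge whose other vertices lie in~$C$. If there are $r\ge1$ bad vertices, then at most $k(t_++1+r)\le k(t_++2r)=o(b)$ vertices need to be avoided, so~(b) allows this.

\emph{Step 3.} Let~$P$ be the set of uncovered vertices of~$C_1$, so $|P|\ge(1-o(1))b-1$, and let~$Q$ be the set of good vertices outside~$V_1$. Form a bipartite graph~$\Gamma$ by joining $v\in P$ to $u\in Q$ if at most $\sqrt\theta n^{k-2}$ $C$-gaps contain both. By~(a) and~(c), each vertex of~$\Gamma$ has $O(\sqrt\theta b)$, and so at most~$b/10$, non-neighbours on the opposite side. A maximum matching of~$\Gamma$ covers~$P$ or~$Q$. Indeed, suppose that it misses $v\in P$ and $u\in Q$. These are non-adjacent, so $b\ge10$. Every vertex of~$P$ is a non-neighbour of~$u$ or is matched to a non-neighbour of~$v$, so $|P|\le b/5$, a contradiction.

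We greedily extend each pair of this matching to an edge of~$H$ using uncovered vertices of~$C$. This is possible by the definition of~$\Gamma$, since throughout the step the number of uncovered vertices in~$C_i$, for $i\ge2$, is at least
\begin{equation}\label{eq_room}
|C_i|-|A\sm(V_1\cup V_i)|-o(n)=n-\sum_{j\ge2}a_j-o(n)\ge\frac nk-o(n).
\end{equation}
Afterwards~$C_1$ or~$Q$ is covered. As $|Q|-|P|\le|A|-n+o(n)\le o(n)$, only~$o(n)$ vertices of~$Q$ remain uncovered.

\emph{Step 4.} We cover the good vertices of~$V_1$; suppose that there are~$N$ of them. If $N<n/(4k)$, then by~(c) and~\eqref{eq_room} we can do this greedily, using uncovered vertices of~$C$. Otherwise take these vertices together with any~$N$ uncovered vertices from each other class. In the subgraph which they induce, a non-edge containing a vertex~$v$ is either a $C$-gap or meets $Q\sm\{v\}$. So by~(a) and~(c) each vertex lies in $O(\theta n^{k-1})$ non-edges of this subgraph, which therefore has a perfect matching by Theorem~\ref{thm_DH}.

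If~$C_1$ was covered in Step~3, then the final matching covers~$V_1$ and has size~$n$. If~$Q$ was covered, then Steps~2--4 use one edge for each vertex of~$A$, and the matching has size $|A|+\lceil t_+\rceil\ge\sum_ja_j$.
\end{proof}

When~$a_1$ is close to~$n$, the extremal structure comes directly from Hall's theorem.

\begin{lemma}\label{lem_large}
An admissible sequence with $p_1=1$ in which $\nu(H)<\sum_ja_j$ for all~$n$ is extremal.
\end{lemma}

\begin{proof}
Here $\sum_{j\ge2}a_j<b=o(n)$. By~\eqref{eq_deg} for sets~$I$ with $1\notin I$, each vertex outside~$V_1$ lies in at most $bn^{k-2}$ non-edges, so there are at most $bn^{k-1}$ non-edges in total. Let~$Y$ be the set of vertices of~$V_1$ lying in more than $n^{k-1}/(2k)$ non-edges; then $k|Y|\le L:=2k^2b$. By Theorem~\ref{thm_DH}, any matching whose edges all meet~$Y$ can be extended to cover $V_1\sm Y$.

Let~$Y'$ consist of those $v\in Y$ for which some set of at most~$L$ vertices outside~$V_1$ meets every edge containing~$v$. Such vertices have degree $o(n^{k-1})$, so $|Y'|\le(1+o(1))b$. Form a bipartite graph~$\Gamma$ by joining $v\in Y'$ to $u\notin V_1$ if more than $Ln^{k-3}$ edges contain both. Given a matching in~$\Gamma$, we can greedily extend its pairs to disjoint edges of~$H$ and then greedily cover $Y\sm Y'$, since at most~$L$ vertices are involved. After this we can cover $V_1\sm Y$. So every matching in~$\Gamma$ misses at least $n-\nu(H)$ vertices of~$Y'$, and the defect form of Hall's theorem gives $S\subseteq Y'$ with
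\begin{equation}\label{eq_hall}
|S|-|N_\Gamma(S)|\ge n-\nu(H)>b-\sum_{j\ge2}a_j>0.
\end{equation}
Let $B_1:=S$ and $B_j:=V_j\sm N_\Gamma(S)$ for $j\ge2$. Each $v\in S$ lies in at most $L^2n^{k-3}=o(bn^{k-2})$ edges inside~$B$, which gives~(E3).

Put $y_j:=b_j-|B_j|$. Then $y_j=O(b)$ for all~$j$, $y_1\ge-o(b)$, and $\sum_jy_j<0$ by~\eqref{eq_hall}. If $1\notin J$, then by averaging some $I$-tuple in~$B$ lies in $o(bn^{m-1})$ edges inside~$B$, so~\eqref{eq_deg} gives
$$-o(bn^{m-1})\le\prod_{j\in J}b_j-\prod_{j\in J}|B_j|=n^{m-1}\Big(\sum_{j\in J}y_j+o(b)\Big).$$
Thus each sum $\sum_{j\in J}y_j$ with $1\notin J$ is at least~$-o(b)$. The average of these sums is $\frac m{k-1}\sum_{j\ge2}y_j<-\frac m{k-1}y_1\le o(b)$. So all these sums are~$o(b)$, as are $\sum_{j\ge2}y_j$ and~$y_1$. This gives~(E1) and~(E2).
\end{proof}

\section{Stability and absorption}\label{sec_abs}

We use the following form of the weak hypergraph regularity lemma~\cite{Chung}. It is obtained by taking a $\rho^2$-regular partition refining the vertex classes and keeping the regular $k$-tuples of density at least~$2\rho^2$. The \emph{type} of a $[k]$-tuple is the set of clusters which it meets.

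\begin{lemma}\label{lem_reg}
For every sufficiently small $\rho>0$ there is~$T_0$ such that the following holds for each $k$-partite $k$-graph~$H$ with vertex classes of sufficiently large size~$n$. There are at most~$T_0$ disjoint sets of a common size~$n'$, called clusters, with equally many inside each class and covering all but at most~$\rho n$ vertices of each class, and a $k$-partite $k$-graph~$R$ whose vertices are the clusters, such that
\begin{enumerate}[(i)]
\item all but at most $\rho n^k$ edges of~$H$ have their type in~$E(R)$, and
\item if $F\in E(R)$, then any subsets of size at least~$\rho n'$ of the~$k$ clusters of~$F$ span at least $\rho^{k+2}(n')^k$ edges of~$H$.
\end{enumerate}
\end{lemma}

We first translate Theorem~\ref{thm_prob} into a statement about matchings.

\begin{lemma}\label{lem_stab}
Let $0\le p_1,\dots,p_k<1$ with $\sigma:=\sum_jp_j\le1$. For every $\xi>0$ there is $\eps>0$ such that the following holds for every $\eta>0$ and all sufficiently large~$n$. Let~$H$ be a $k$-partite $k$-graph with vertex classes of size~$n$ in which, for all~$I$, every $I$-tuple lies in at most $(q(J)+\eps)n^m$ non-edges. If $\nu(H)\le\min\{\sigma+\eps,1-\eta\}n$, then there is $B\subseteq V(H)$ with
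\begin{equation}\label{eq_sparse}
e(B)\le\xi n^k\quad\text{and}\quad\big||B_j|-(1-p_j)n\big|\le\xi n\text{ for all }j.
\end{equation}
\end{lemma}

\begin{proof}
Choose~$\eps$ so that any independent $[0,1]$-valued random variables with
\begin{equation}\label{eq_approx}
\sum_j\EE X_j\le\sigma+2\eps\quad\text{and}\quad\PP(X_J<1)\le q(J)+2\eps\text{ for all }J
\end{equation}
satisfy $|\PP(X_j<1/k)-(1-p_j)|\le\xi$ for all~$j$. Such an~$\eps$ exists by compactness. Indeed, the condition $X_J<1$ is open, so any weak limit as $\eps\to0$ of distributions satisfying~\eqref{eq_approx} meets the hypotheses of Theorem~\ref{thm_prob}.

Choose~$\zeta$ small in terms of $\eps,\eta,\xi$, and~$\rho$ much smaller, and apply Lemma~\ref{lem_reg}. If~$(x_F)$ is a maximum fractional matching of~$R$, then by~(ii) we can greedily choose a matching in~$H$ with $\lfloor(1-\rho)n'x_F\rfloor$ edges of each type~$F$. So $n'\sum_Fx_F\le\nu(H)+2\rho n$. Take a minimum fractional vertex cover of~$R$, and give each vertex of~$H$ the weight of its cluster, or zero if it has none. By duality this defines $w:V(H)\to[0,1]$ of total weight at most $\nu(H)+2\rho n$, and at most~$\rho n^k$ edges have weight less than~$1$.

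Let~$c_j$ be the $\lceil\zeta n\rceil$th smallest weight in~$V_j$, let $c:=\sum_jc_j$, and let $s:=\nu(H)/n+2\rho+k\zeta$, so $s<\min\{1,\sigma+2\eps\}$. Fewer than~$\zeta n$ vertices of~$V_j$ have weight below~$c_j$, so
$$\sum_j\sum_{v\in V_j}(w(v)-c_j)_+\le(s-c)n.$$
In particular $c\le s<1$. For $v\in V_j$ put $w'(v):=\min\{1,(w(v)-c_j)_+/(1-c)\}$. Then~$w'$ has total weight at most~$sn$ and vanishes on at least~$\zeta n$ vertices of each class. Call an edge \emph{light} if its $w'$-weight is less than~$1$. A light edge has $w$-weight less than~$1$, so there are at most~$\rho n^k$ light edges.

For each~$I$, some $I$-tuple of $w'$-weight zero lies in at most $\rho\zeta^{-\ell}n^m\le\eps n^m$ light edges. Hence the $w'$-weights~$X_j$ of independent uniformly random vertices of the classes~$V_j$ satisfy~\eqref{eq_approx}. Every edge inside $B:=\{v:w'(v)<1/k\}$ is light, so~$B$ satisfies~\eqref{eq_sparse}.
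\end{proof}

Next comes the absorbing lemma. Its proof follows the method of~\cite{Han,RRS}. For a map~$\phi$ from vertices to an abelian group we write $\phi(W):=\sum_{v\in W}\phi(v)$.

\begin{lemma}\label{lem_abs}
For all $0<c,\eps<1$ there is $\gamma>0$ such that the following holds for large~$n$. If~$H$ is a $k$-partite $k$-graph with vertex classes of size~$n$ and $\delta_1^*(H)\ge cn^{k-1}$, then there are a map~$\phi$ from~$V(H)$ to an abelian group, a set~$V_0$ of at most~$\eps n$ vertices and a matching~$M$ of size at most~$\eps n$ such that
\begin{enumerate}[(i)]
\item all but at most $\eps n^k$ edges~$e$ have $\phi(e)=0$, and
\item if $M'\subseteq M$ with $|M\sm M'|\le2k$, and~$W$ is a set of at most~$\gamma n$ vertices outside $V_0\cup V(M')$ with $\phi(W)=0$, then $H[W\cup V(M')]$ has a perfect matching.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem_reg} with~$\rho$ small in terms of~$c$ and~$\eps$. In the free abelian group on the clusters, identify each $F\in E(R)$ with the sum of its clusters, and let~$\Lambda$ be the subgroup generated by~$E(R)$. Let~$\phi(v)$ be the image modulo~$\Lambda$ of the cluster containing~$v$, or zero if there is none. Then~(i) holds.

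Let $r:=\lceil2/c\rceil$. Call distinct $u,v\in V_i$ \emph{close} if at least $n^{k-1}/r^2$ of the $([k]\sm\{i\})$-tuples form an edge with each of them. By inclusion--exclusion, any~$r$ vertices of~$V_i$ include a close pair. Let~$V_0$ consist of the vertices in no cluster and those close to fewer than~$\rho n'$ vertices of their own cluster. Each cluster has at most $r(\rho n'+1)\le n'/4$ vertices in~$V_0$, as otherwise we could greedily choose~$r$ of them with no close pair. In particular $|V_0|\le\eps n$.

Call a $[k]$-tuple $x=\{v_1,\dots,v_k\}$ \emph{suitable} if it avoids~$V_0$ and its type is in~$E(R)$. An \emph{absorber} for~$x$ is a sequence of~$k$ disjoint edges $f_i\cup\{u_i\}$, $i\in[k]$, avoiding~$x$, such that $u_i\in V_i$ and such that $\{u_1,\dots,u_k\}$ and all the sets $f_i\cup\{v_i\}$ are edges. These last $k+1$ edges cover exactly~$x$ and the vertices of the absorber. By Lemma~\ref{lem_reg}(ii) there are at least $\rho^{k+2}(n')^k$ edges $\{u_1,\dots,u_k\}$ with each~$u_i$ close to~$v_i$. So each suitable tuple has at least $\beta n^{k^2}$ absorbers, for some $\beta=\beta(k,c,\eps)>0$.

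Let~$\tau$ be small in terms of $\beta,\eps$ and~$T_0$, and select each sequence of~$k$ disjoint edges independently with probability $\tau n^{1-k^2}$. By the Chernoff and Markov inequalities, with positive probability at most~$2\tau n$ sequences are selected, at most $2k^3\tau^2n$ pairs of them intersect, and they include at least $3\beta\tau n/4$ absorbers for each suitable tuple. Deleting the intersecting pairs leaves a matching~$M_1$ containing at least $\beta\tau n/2$ disjoint absorbers for each suitable tuple. Using Lemma~\ref{lem_reg}(ii), greedily choose a matching~$M_2$ avoiding $V_0\cup V(M_1)$ with $\lceil\tau n\rceil$ edges of each type in~$E(R)$. Put $M:=M_1\cup M_2$.

Let~$M'$ and~$W$ be as in~(ii). The vector counting the vertices of~$W$ in each cluster lies in~$\Lambda$, so equals $\sum_Fc_FF$ for some integers~$c_F$. By fixing a basis of~$\Lambda$ for each of the finitely many possible~$R$, we may ensure that $\sum_F|c_F|\le C|W|$, where $C=C(k,T_0)$. For each~$F$ with $c_F<0$, add to~$W$ the vertices of~$|c_F|$ edges of type~$F$ in $M_2\cap M'$. The resulting set can be partitioned into at most~$C\gamma n$ suitable tuples, and we cover each using a different absorber in $M_1\cap M'$. Both steps are possible if~$\gamma$ is small enough.
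\end{proof}

The last lemma of this section uses the degree condition to restrict the labels. For subsets~$L_j$ of an abelian group, $L_K$ denotes the sumset $\sum_{j\in K}L_j$.

\begin{lemma}\label{lem_group}
Let $1>p_1\ge\dots\ge p_k\ge0$ with $\sum_jp_j=1$. Let $Y_1,\dots,Y_k$ be independent random elements of an abelian group, with finite supports $L_1,\dots,L_k$, such that
\begin{equation}\label{eq_label}
\PP(Y_J=-y)\ge1-q(J)\qquad\text{for all~$J$ and all $y\in L_I$.}
\end{equation}
Then $\Sigma:=L_{[k]}$ is a subgroup. If moreover $\PP(Y_{[k]\sm\{i\}}=-y)\ge1/2$ for all $i\in[k]$ and $y\in L_i$, then $|\Sigma|\le2$.
\end{lemma}

\begin{proof}
Note that $p_1,p_2>0$. We first show that if the group is~$\mathbb Z$, then every~$Y_j$ is constant. Suppose not. Changing all signs if necessary we have $\EE Y_{[k]}\le0$, so $T:=-\sum_j\min L_j$ is positive. The variables $X_j:=(Y_j-\min L_j)/T$ have $\sum_j\EE X_j\le1$, and~\eqref{eq_label} with $y=\min L_I$ gives $\PP(X_J=1)\ge1-q(J)$. By Theorem~\ref{thm_prob} each~$X_j$ is Bernoulli with mean~$p_j$. But then $\PP(X_J=1)<1-q(J)$ whenever $\{1,2\}\subseteq J$, a contradiction.

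Now consider a general group. Translating the~$Y_j$ by elements with sum zero affects neither the hypotheses nor~$\Sigma$. Since $0\in\Sigma$, we may therefore assume that $0\in L_j$ for all~$j$. We distinguish two cases according to whether
\begin{equation}\label{eq_third}
\PP(Y_{[k]\sm\{i\}}=-y)>1/3\qquad\text{for all $i\ge2$ and $y\in L_i$.}
\end{equation}
The hypothesis of the final assertion implies~\eqref{eq_third}.

{\bf Case 1:} \eqref{eq_third} fails, say for~$i$. By~\eqref{eq_label} the probability in~\eqref{eq_third} is at least $1-q(J)$ whenever $i\notin J$. Since $1-e^{-1/2}>1/3$, every~$J$ with $i\notin J$ has $\sum_{j\in J}p_j<1/2$. This implies that $p_1<1/2$, so $p_3>0$. It also implies that $2m<k$, since otherwise the first~$m$ indices other than~$i$ give a sum of at least $p_1+(1-p_1-p_i)/2\ge1/2$.

Hence for any $h\in[k]$ there are disjoint $m$-sets~$J$ and~$J'$ avoiding~$h$ with $q(J),q(J')<1$. By~\eqref{eq_label}, $L_J+L_h\subseteq-L_{J'}$ and $L_{J'}\subseteq-L_J$. So $L_J+L_h=L_J$, and thus $\Sigma+L_h=\Sigma$. As~$h$ was arbitrary, $\Sigma+\Sigma=\Sigma$, and so the finite set~$\Sigma$ is a subgroup.

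{\bf Case 2:} \eqref{eq_third} holds. Then $|L_i|\le2$ for $i\ge2$; let $N:=\{i\ge2:|L_i|=2\}$. Applying~\eqref{eq_label} with $1\in I$ and $2\in J$ shows that $-L_1\subseteq L_{[k]\sm\{1\}}$. So $\Sigma=\{0\}$ if~$N$ is empty, and we assume that it is not.

Let $i,j\in N$ be distinct, with $L_i=\{x_0,x_1\}$ and $L_j=\{y_0,y_1\}$. We claim that $x_1-x_0=\pm(y_1-y_0)$. By symmetry we may assume that $\pi:=\PP(Y_i=x_1)$ and $\pi':=\PP(Y_j=y_1)$ satisfy $\pi'\le\pi\le1/2$. If the claim fails, then the four elements $x_r+y_s$ are distinct, so the probabilities $w_{rs}:=\PP(Y_{[k]\sm\{i,j\}}=-x_r-y_s)$ have sum at most~$1$. By~\eqref{eq_third} for $x_0$, $x_1$ and~$y_1$, each of
$$(1-\pi')w_{00}+\pi'w_{01},\qquad(1-\pi')w_{10}+\pi'w_{11},\qquad(1-\pi)w_{01}+\pi w_{11}$$
exceeds~$1/3$. But in the sum of these expressions each~$w_{rs}$ has coefficient at most~$1$. This proves the claim.

After a further translation, compensated in~$Y_1$, we thus have $L_i=\{0,g\}$ for all $i\in N$ and some $g\ne0$, and
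$$-L_1\subseteq L_{[k]\sm\{1\}}=\{0,g,\dots,|N|g\}.$$
Suppose that the listed elements are distinct. Replace the value~$g$ of each~$Y_i$ with $i\in N$ by the integer~$1$, and each value~$-rg$ of~$Y_1$, where $0\le r\le|N|$, by the integer~$-r$. This preserves the event $Y_{[k]}=0$, and so gives a non-constant integer solution of~\eqref{eq_label}, which is impossible. Therefore~$g$ has order at most~$|N|$, and $\Sigma=\langle g\rangle$. Finally, for $i\in N$ the support of $Y_{[k]\sm\{i\}}$ contains a translate of $\{0,g,\dots,(|N|-1)g\}=\Sigma$. Under the additional hypothesis this support is~$-L_i$, so $|\Sigma|\le2$.
\end{proof}

\section{Proof of Theorems~\ref{thm_main} and~\ref{thm_perfect}}\label{sec_proof}

We prove the two theorems together, as the arguments differ only in the final step.

\begin{proof}
Suppose that one of the theorems fails for arbitrarily large~$n$; by Theorem~\ref{thm_BM} we may assume that it does so for a fixed $\ell\le k-2$. Decreasing the~$a_j$ preserves~\eqref{eq_deg}, so we may assume that $\sum_ja_j\le n-1$ in the case of Theorem~\ref{thm_main}, and that $n-1<\sum_ja_j<n$ in the case of Theorem~\ref{thm_perfect}. Relabelling the classes and passing to a subsequence, we obtain an admissible sequence in which $\nu(H)<\sum_ja_j$.

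By Lemma~\ref{lem_ext} no subsequence is extremal, so $p_1<1$ by Lemma~\ref{lem_large}. Thus~$b$ is linear in~$n$, and sets satisfying~\eqref{eq_sparse} with $\xi=o(1)$ would satisfy (E1)--(E3). It follows that there is a constant $\xi>0$ such that, for large~$n$, no set~$B$ satisfies~\eqref{eq_sparse} with~$2\xi$ in place of~$\xi$. If $\sum_jp_j<1$ this contradicts Lemma~\ref{lem_stab}. So $\sum_jp_j=1$, and hence $p_2>0$. Each $i\in[k]$ is avoided by some~$J$ which meets $\{1,2\}$, so $\delta_1^*(H)\ge cn^{k-1}$ with $c:=p_2/2$.

Apply Lemma~\ref{lem_abs} with $\eps=\eps(n)$ tending to zero, obtaining $\gamma$, $\phi$, $V_0$ and~$M$. We let~$\eps$ decrease so slowly that $\gamma n\to\infty$ and that Lemma~\ref{lem_stab}, with our fixed~$\xi$ and with $\eta=\gamma/(2k)$, applies whenever the classes have size at least~$n/2$.

Consider the vertices outside~$V_0$ which lie in at most $cn^{k-1}/2$ edges~$e$ with $\phi(e)\ne0$; these are all but~$o(n)$ vertices. Partition them into \emph{parts} according to their class and their value of~$\phi$. A $([k]\sm\{i\})$-tuple forms zero-sum edges with vertices of at most one part of~$V_i$, so each class has at most~$2/c$ parts. Passing to a subsequence, we may assume that the number of parts in each class is constant, that the set~$\mathcal E$ of $k$-tuples of parts (one from each class) whose $\phi$-values sum to zero is constant, and that the size of each part divided by~$n$ converges. Discard the parts for which this limit is zero. We call the vertices of the remaining parts \emph{ordinary}, and the other~$o(n)$ vertices \emph{exceptional}.

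Let~$G$ be the abelian group generated by the remaining parts, subject to the relations that each $k$-tuple of them in~$\mathcal E$ has sum zero. This group does not depend on~$n$. For an ordinary vertex~$v$ let $\psi(v)\in G$ be the element given by its part. If~$W$ is a set of ordinary vertices with $\psi(W)=0$, then $\phi(W)=0$. Moreover all but $o(n^k)$ edges~$e$ consist of ordinary vertices and have $\psi(e)=0$. Let $Y_1,\dots,Y_k$ be independent, where~$Y_j$ has the limiting distribution of~$\psi(v)$ for a random ordinary vertex $v\in V_j$. Since all parts have linear size, averaging~\eqref{eq_deg} over the $I$-tuples from any given parts proves~\eqref{eq_label}. So by Lemma~\ref{lem_group} the values of~$\psi$ on $[k]$-tuples of ordinary vertices form a subgroup~$\Sigma$. In particular $\psi(W)\in\Sigma$ for every balanced set~$W$ of ordinary vertices. In the case of Theorem~\ref{thm_perfect}, the same averaging shows that the final assertion of Lemma~\ref{lem_group} applies, so $|\Sigma|\le2$.

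Let~$Z$ be a balanced set of bounded size meeting at most~$2k$ edges of~$M$, to be specified below, and let~$M'$ consist of the edges of~$M$ which avoid~$Z$. Since $\delta_1^*(H)\ge cn^{k-1}$, we can greedily cover the exceptional vertices outside $Z\cup V(M')$ by a matching of size~$o(n)$ avoiding this set. Deleting this matching and $Z\cup V(M')$ leaves a $k$-graph~$H'$ with classes of a common size $n-o(n)$. By Lemma~\ref{lem_stab} and the choice of~$\xi$, some matching in~$H'$ leaves uncovered only a set~$W$ of at most $\gamma n/2$ vertices. The set~$W$ is balanced and consists of ordinary vertices. By Lemma~\ref{lem_abs}(ii),
\begin{enumerate}
\item[$(*)$] if $Z'\subseteq Z$ consists of ordinary vertices and $\psi(W\cup Z')=0$, then~$H$ has a matching covering exactly the vertices outside $Z\sm Z'$.
\end{enumerate}

For Theorem~\ref{thm_main}, let~$Z$ consist of ordinary vertices outside~$V(M)$ and meet every part. Since $\psi(W\cup Z)\in\Sigma$, there is a $[k]$-tuple $x\subseteq Z$ with $\psi(x)=\psi(W\cup Z)$. Applying~$(*)$ to $Z'=Z\sm x$ gives $\nu(H)\ge n-1$, a contradiction.

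For Theorem~\ref{thm_perfect}, if $|\Sigma|=1$ then taking $Z=\emptyset$ gives a perfect matching. If $|\Sigma|=2$, then some class~$V_i$ contains ordinary vertices~$u$ and~$u'$ with $\psi(u)\ne\psi(u')$. Both have degree greater than $n^{k-1}/2$, so some $([k]\sm\{i\})$-tuple~$f$ forms an edge with each of them. Let~$f'$ be an $([k]\sm\{i\})$-tuple of ordinary vertices disjoint from~$f$, and take $Z:=f\cup f'\cup\{u,u'\}$. Then $\psi(W\cup f'\cup\{u\})$ and $\psi(W\cup f'\cup\{u'\})$ are distinct elements of~$\Sigma$, so one of them, say the first, is zero. By~$(*)$ there is a matching covering exactly the vertices outside the edge $f\cup\{u'\}$. So~$H$ has a perfect matching, again a contradiction.
\end{proof}

\section{Concluding Remarks}

When the space barrier dominates and~$k$ does not divide~$n-1$, Corollary~\ref{cor_dirac} determines $m'_\ell(k,n)$ only to within $O(n^{k-\ell-1})$. For $\ell=1$ the exact value is known for every residue~\cite{HLWY,LM,LWYuan}, and it would be interesting to find it for the remaining~$\ell$.

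Theorem~\ref{thm_main} concerns degree conditions which have the shape of those of a space barrier. One can ask whether space barriers are extremal for arbitrary conditions. Specifically, suppose that $\nu(H)\le(1-\eta)n$ for a fixed $\eta>0$. Must there be non-negative $a_1,\dots,a_k$ with sum~$\nu(H)$ such that
$$\delta_I(H)\le n^{k-|I|}-\prod_{j\notin I}(n-a_j)+o(n^{k-|I|})$$
for all $I\subsetneq[k]$ simultaneously? Inequality~\eqref{eq_chain} is a statement of this kind for the sets~$I$ of size one, but we do not know how to treat sets of all sizes at once.

\end{document}
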